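\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\title{The mean distance in the Brownian sphere\\ and the cubic oscillator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\def\proof{\noindent{\bf Proof:}\hskip10pt}
\def\QED{\hfill $\Box$\medskip}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\e{{\rm e}}
\def\d{{\rm d}}
\def\i{{\rm i}}
\def\A{{\mathcal A}}
\def\En{{\mathcal E}}
\def\L{{\mathcal L}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\begin{document}
\maketitle

\begin{abstract}
Let $X_1(t),X_2(t),\ldots$ be the volumes of the pieces left when the ball of radius $t$ around a typical point is removed from the Brownian sphere. We determine the law of the area $A=\int_0^\infty\sum_iX_i(t)\,\d t$ of this fragmentation, which is the mean distance to that point. Its double Laplace transform is the derivative of the ground state energy of the imaginary cubic oscillator, and its moments are given by the Bender--Wu coefficients. For the Brownian disk we obtain a Darling--Louchard formula, in which the zeros of the ground state replace those of the Airy function. There is an exact discrete counterpart: symmetric functions of the distances in planar maps count maps on non-orientable surfaces.
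\end{abstract}

{\bf Key words:} Brownian sphere, area, Airy distribution, cubic oscillator, Painlev\'e equation, non-orientable maps.

\section{Introduction}

The area $A_{\rm Exc}$ under the standard Brownian excursion is known for three exact results; see the survey \cite{janson}. Its moments obey the quadratic recursion of Tak\'acs \cite{takacs}, which is a Riccati equation in disguise. Its Laplace transform is given by the formula of Darling \cite{darling} and Louchard \cite{louchard},
\begin{equation}\label{DL}
\E(\e^{-\mu A_{\rm Exc}})=\sqrt{2\pi}\,\mu\sum_{j\geq1}\exp(2^{-1/3}\mu^{2/3}\alpha_j)\,,
\end{equation}
where the $\alpha_j<0$ are the zeros of the Airy function. Finally, Spencer \cite{spencer} showed that its $k$-th moment gives the asymptotic number of connected graphs with $k$ independent cycles.

Bertoin \cite{bertoin} extended the first of these results by viewing $A_{\rm Exc}$ as the area of a fragmentation. The same quantity makes sense for any compact metric space with a root $\rho$ and a finite volume measure. If $X_1(t),X_2(t),\ldots$ are the volumes of the components of $\{x:d(\rho,x)>t\}$, then in a geodesic space
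$$\int_0^\infty\sum_iX_i(t)\,\d t=\int d(\rho,x)\,{\rm vol}(\d x)\,.$$
When the space is a self-similar fragmentation tree, Bertoin characterized the law of this area by an integro-differential equation, and deduced a recursion for its moments.

We consider here the two-dimensional analogue of the Brownian tree, namely the Brownian sphere, which is the scaling limit of random planar maps \cite{LGmap,Mmap}. Let $e$ be a standard Brownian excursion and, given $e$, let $(Z_s,0\leq s\leq1)$ be centered Gaussian with covariance $\min_{[s,t]}e$. The distances to a uniform point $\rho$ of the Brownian sphere of unit volume are given by $Z-\min Z$. Our object is therefore
$$A=\int_0^1(Z_s-\min Z)\,\d s\,.$$
By Chassaing and Schaeffer \cite{CS}, $A$ is the limit in law of $(9/8)^{1/4}n^{-5/4}\sum_vd(\rho,v)$ in a uniform rooted planar quadrangulation with $n$ faces. The equation of \cite{bertoin} does not apply, because the future of a piece depends on its boundary length as well as on its volume; see \cite{BCK}.

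The known exact laws for distances in the Brownian sphere mostly concern two points \cite{AW,BDG1,delmas} or three points \cite{BG3}, whereas $\E(A^k)$ involves $k+1$ points. The two terms of $A$ have been studied separately, $\min Z$ by Delmas \cite{delmas} and $\int Z_s\d s$ by Chassaing and Janson \cite{CJ}, and this yields $\E(A)$ and $\E(A^2)$. To our knowledge, neither the law of $A$ nor its higher moments had been found.

We show that all three results on $A_{\rm Exc}$ have exact analogues in dimension two. The Airy equation is replaced by the Schr\"odinger equation with an imaginary cubic potential, and cycles of graphs are replaced by cross-caps of surfaces. The next section states the results, and Section 3 contains the proofs.

\section{Main results}

For $\lambda,\mu>0$, consider the operator
$$H_{\lambda,\mu}=-\frac{9\mu^2}{4}\frac{\d^2}{\d t^2}+\i\Big(\frac23t^3+\lambda t\Big)$$
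on $L^2(\R)$. It is not self-adjoint, but its spectrum consists of positive simple eigenvalues \cite{DDT,shin,GM}. We write $\En(\lambda,\mu)$ for the smallest one.

\begin{theorem}\label{T1}
For every $\lambda,\mu>0$,
\begin{equation}\label{main}
\int_0^\infty\Big(1-\E\big(\e^{-\lambda v-\mu v^{5/4}A}\big)\Big)\frac{\d v}{2\sqrt{2\pi v^3}}=\frac{\partial\En}{\partial\lambda}(\lambda,\mu)\,.
\end{equation}
\end{theorem}

This determines the law of $A$, by Laplace inversion. To read off the moments, let $\sum_{j\geq0}e_j\beta^j$ be the perturbation series of the lowest eigenvalue of $-\d^2/\d s^2+s^2+\i\sqrt\beta s^3$. Its coefficients are computed by the Bender--Wu recursion \cite{BW,BD}: $e_0=1$, $P_0=1$, and there are unique numbers $e_j$ and polynomials $P_n$ with $P_n(0)=0$ such that
$$P_n''(y)+2yP_n'(y)=y^3P_{n-1}(y)+\sum_{1\leq j\leq n/2}e_jP_{n-2j}(y)\,,\qquad n\geq1\,.$$
One finds $e_1=11/16$, $e_2=-465/256$ and $e_3=39709/4096$.

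\begin{corollary}\label{C1}
The moments $M_k=\E(A^k)$ determine the law of $A$, and
$$M_k=\frac{18\sqrt\pi\;k!}{(3\cdot2^{1/4})^k\,\Gamma((5k-6)/4)}\,(-1)^ke_{k-1}\,,\qquad k\geq1\,.$$
\end{corollary}

The first values are
$$M_1=\frac{3\sqrt\pi}{2^{5/4}\Gamma(3/4)}\,,\quad M_2=\frac{11\sqrt{2\pi}}8\,,\quad M_3=\frac{93\sqrt\pi}{2^{11/4}\Gamma(1/4)}\,,\quad M_4=\frac{39709}{2880}\,.$$
The second can be checked independently. Invariance under re-rooting gives $M_2=\E((\min Z)^2)-\E((\int Z_s\d s)^2)$, and these two terms equal $\frac32\sqrt{2\pi}$ and $\frac18\sqrt{2\pi}$.

Small values of $A_{\rm Exc}$ are governed by the first Airy zero. For the sphere, this role is played by the first singularity of the ground state energy.

\begin{corollary}\label{C2}
There is $\lambda_*\in(0,\infty)$ such that $\En(\cdot,1)$ extends analytically to $\{{\rm Re}\,\lambda>-\lambda_*\}$ and is singular at $-\lambda_*$. Moreover
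$$\lim_{x\to0+}x^4\log\P(A\leq x)=-\frac{4^4}{5^5}\,\lambda_*^5\,.$$
\end{corollary}

In the numerical study \cite{DT}, this singularity is the point where the two lowest eigenvalues merge and leave the real axis. The value found there corresponds to $\lambda_*\approx2.83$. We shall not use these facts.

We next turn to the free Brownian disk with perimeter $\ell$, rooted at a uniform point $\rho$ of its boundary \cite{LGdisk}. Write $\E_\ell$ for the expectation, $V_{\rm D}$ for the volume, and $A_{\rm D}=\int d(\rho,x)\,{\rm vol}(\d x)$. Let $\psi$ be the entire function such that $t\mapsto\psi(\i t)$ is the ground state of $H_{\lambda,\mu}$, so that
$$\frac{9\mu^2}4\psi''(z)=\Big(\frac23z^3-\lambda z+\En(\lambda,\mu)\Big)\psi(z)\,.$$
Here is the analogue of \eqref{DL}.

\begin{theorem}\label{T2}
The zeros $z_1>z_2>\cdots$ of $\psi$ are real and negative, and for every $\ell>0$,
$$\E_\ell\big(\e^{-\lambda V_{\rm D}-\mu A_{\rm D}}\big)=\sqrt{6\pi}\,\mu\,\ell^{5/2}\sum_{j\geq1}\e^{\ell z_j}\,.$$
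\end{theorem}

Our last theorem is about finite maps, with loops and multiple edges allowed. Let $u,b,p_1,p_2,\ldots$ be indeterminates, and set
$$W_n=\sum_{\mathfrak m}\ \prod_v\big(u+b\,d(\rho,v)\big)\prod_fp_{\deg f}\,.$$
The sum is over rooted planar maps whose root face has degree $n$, and $\rho$ is the root vertex. The products are over all vertices and over all faces other than the root face. In particular $W_0=u$.

\begin{theorem}\label{T3}
For every $n\geq0$,
\begin{equation}\label{tutte}
W_{n+1}=\sum_{i+j=n-1}W_iW_j+\sum_{k\geq1}p_kW_{n+k-1}+b\,n\,W_{n-1}\,.
\end{equation}
\end{theorem}

For $b=0$ this is Tutte's equation. Deleting the root edge may change distances throughout the map, yet their total effect is the last term of \eqref{tutte}, which has a topological meaning.

Indeed, consider a rooted map on an arbitrary closed surface, with Euler characteristic $2-k$; we call $k$ its Euler genus. The root edge is of one of four kinds \cite{BC,lacroix}. It is a bridge, or it separates two faces, or it is twisted and its deletion lowers $k$ by one, or it is a handle and its deletion lowers $k$ by two. A map is {\it unhandled} if no handle is met when root edges are deleted one after the other. Every map on the projective plane is unhandled. We can now state the analogue of Spencer's theorem.

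\begin{corollary}\label{C3}
{\rm (i)} Fix the degree of the root face and the number of other faces of each degree. Let $\Delta_k(\mathfrak m)$ be the $k$-th elementary symmetric function of the distances $d(\rho,v)$. Then the sum of $\Delta_k(\mathfrak m)$ over rooted planar maps with these degrees is the number of rooted unhandled maps of Euler genus $k$ with these degrees. In particular,
$$\sum_{\mathfrak m\ {\rm planar}}\ \sum_vd(\rho,v)=\#\{\hbox{rooted maps on the projective plane}\}\,.$$
{\rm (ii)} Let $q_{n,k}$ be the number of rooted unhandled quadrangulations, bipartite or not, with $n$ faces and Euler genus $k$. Then
$$\frac{q_{n,k}}{q_{n,0}}\sim\frac{M_k}{k!}\Big(\frac89\Big)^{k/4}n^{5k/4}\qquad\hbox{as }n\to\infty\,.$$
\end{corollary}

For example, the distances to the root in the $9$ rooted planar maps with two edges add up to $10$, and there are $10$ rooted maps with two edges on the projective plane.

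Several tools in the proofs come from other subjects. The Lax pair of the first Painlev\'e equation is classical, and it is known to degenerate to a cubic oscillator at a pole; see D. and G. Chudnovsky \cite{CC} and Masoero \cite{masoero}. The commutator used for Theorem \ref{T3} is a version of the string equation of matrix models \cite{douglas}, and \eqref{tutte} is the loop equation of the Bethe ansatz studied in \cite{EM}. Links between distances in planar maps and tridiagonal matrix models or maps of arbitrary genus appear in \cite{AAM,FG}. What is new here is that these objects compute the law of the distances.

\section{Proofs}

We first encode $A$ by a solution of the first Painlev\'e equation with a pole at the origin. We then show that the left-hand side of \eqref{main} is the derivative of the free coefficient $E$ in its Laurent series. The third subsection derives a Riccati equation containing $E$, from which Theorems \ref{T1} and \ref{T2} follow. The last two subsections deal with small values and with finite maps.

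\subsection{A Painlev\'e transcendent}

Let $\N_x$ be the excursion measure of the Brownian snake started from $x$; see \cite{LGbook}. We write $(Z_s,0\leq s\leq\sigma)$ for the head of the snake, and set under $\N_0$
$$R=-\min Z\,,\qquad\A=\int_0^\sigma(Z_s+R)\,\d s\,.$$
We have $\N_0(\sigma\in\d v)=\d v/(2\sqrt{2\pi v^3})$, so that $\N_0(1-\e^{-\lambda\sigma})=\sqrt{\lambda/2}$. Given $\sigma=v$, the process $(v^{-1/4}Z_{vs})$ has the law of the process in the introduction. The left-hand side of \eqref{main} is thus
$$\Phi(\lambda,\mu)=\N_0\big(1-\e^{-\lambda\sigma-\mu\A}\big)\,.$$
Recall from \cite{delmas} that
\begin{equation}\label{range}
\N_0(R>x)=\frac3{2x^2}\,,\qquad\N_0(\e^{-\lambda\sigma};R>x)=\frac{3\sqrt{\lambda/2}}{\sinh^2((2\lambda)^{1/4}x)}\,.
\end{equation}
Taking $\lambda=2$ and using scaling, we get for all $t,v>0$
$$\N_0(R>t\mid\sigma=1)\,\N_0(\e^{-2\sigma};\sigma>v)\leq3/\sinh^2(\sqrt2\,tv^{1/4})\,.$$
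Since $A\leq\max Z-\min Z$, all exponential moments of $A$ are finite. Hence $A$ is determined by its moments, and $\Phi<\infty$.

For $\lambda\geq0$, $\mu>0$ and $x>0$, define
$$U(x)=\N_x\Big(1-{\bf 1}_{\{\min Z>0\}}\exp\Big(-\int_0^\sigma(\lambda+\mu Z_s)\,\d s\Big)\Big)\,.$$
By translation invariance, $U(x)=3/(2x^2)+w(x)$, where
\begin{equation}\label{w}
w(x)=\N_0\big(1-\e^{-\lambda\sigma-\mu\A-\mu(x-R)\sigma};R<x\big)\,.
\end{equation}

\begin{lemma}\label{L1}
The function $w$ increases from $0$ to $\infty$, and $w(x)\leq\Phi(\lambda,\mu)+\sqrt{\mu x/2}$. Further,
\begin{equation}\label{PI}
\tfrac12U''=2U^2-\lambda-\mu x\,,
\end{equation}
and there is a real number $E=E(\lambda,\mu)$ such that $U$ has the convergent expansion
\begin{equation}\label{laurent}
U(x)=\frac3{2x^2}+\frac\lambda5x^2+\frac\mu3x^3-\frac{2E}{21}x^4+\cdots
\end{equation}
near the origin.
\end{lemma}

\proof The bound follows from the subadditivity of $y\mapsto1-\e^{-y}$. The limits follow from dominated and monotone convergence, as $R>0$ a.e. and $\N_0$ is infinite.

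Let $I$ be an open interval with compact closure in $(0,\infty)$. Let ${\mathcal Z}^I$ be the exit measure from $I$, and ${\mathcal Y}^I$ the occupation measure of the paths that have not left $I$. The special Markov property gives, for $x\in I$,
$$U(x)=\N_x\Big(1-\exp\Big(-\int U\,\d{\mathcal Z}^I-\int(\lambda+\mu y)\,{\mathcal Y}^I(\d y)\Big)\Big)\,.$$
By Dynkin's theorem \cite{dynkin}, a function of this form solves \eqref{PI} in $I$.

After affine changes of variables, \eqref{PI} is the first Painlev\'e equation, whose solutions are meromorphic in the plane \cite{GLS}. So $U$ has a pole at $0$. Substituting its Laurent series in \eqref{PI} gives \eqref{laurent}, the coefficient of $x^4$ being left free. \QED

\subsection{The free coefficient}

From now on $\lambda>0$. By \eqref{w}, $w$ is holomorphic in $\lambda$ and locally bounded on $[0,\infty)\times\{{\rm Re}\,\lambda>0\}$. The integrated form of \eqref{PI} then shows that $U'(x)$ and $U''(x)$ are holomorphic in $\lambda$, and that \eqref{PI} may be differentiated in $\lambda$.

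\begin{lemma}\label{L2}
The function $E(\cdot,\mu)$ is analytic on $(0,\infty)$, and $\partial_\lambda E=\Phi$.
\end{lemma}

\proof Put ${\mathcal H}=\frac14U'^2-\frac23U^3+(\lambda+\mu x)U$. Then ${\mathcal H}'=\mu U$ by \eqref{PI}, and ${\mathcal H}(x)=-3\mu/(2x)+E+O(x)$ by \eqref{laurent}. Hence for every $x>0$,
\begin{equation}\label{energy}
E={\mathcal H}(x)+\frac{3\mu}{2x}-\mu\int_0^xw(y)\,\d y\,,
\end{equation}
which proves analyticity. Next, let
\begin{equation}\label{h}
h(x)=\partial_\lambda U(x)=\N_0\big(\sigma\e^{-\lambda\sigma-\mu\A-\mu(x-R)\sigma};R<x\big)\,.
\end{equation}
This function is bounded by $\N_0(\sigma\e^{-\lambda\sigma})$. By Fubini's theorem,
$$F(x):=w(x)-\mu\int_0^xh(y)\,\d y=\N_0\big(1-\e^{-\lambda\sigma-\mu\A};R<x\big)\,.$$
Thus $F(\infty)=\Phi$, and $0\leq F'(x)\leq3x^{-3}$ by \eqref{range}. It follows that
$$g:=\mu h-U'=3x^{-3}-F'$$
lies between $0$ and $3x^{-3}$. Since $\partial_\lambda{\mathcal H}=\frac12(U'h'-U''h)+U$, differentiating \eqref{energy} gives
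\begin{equation}\label{dE}
\partial_\lambda E=\tfrac12(g'h-gh')(x)+\frac3{2x^2}+F(x)\,.
\end{equation}
Now let $x\to\infty$. By Lemma \ref{L1}, $h''=8Uh-2=O(x^{1/2})$ and $g''=8Ug=O(x^{-5/2})$. The inequality
\begin{equation}\label{interp}
|f'(x)|\leq2\sup_{[x,x+1]}|f|+\sup_{[x,x+1]}|f''|
\end{equation}
yields $h'=O(x^{1/2})$ and $g'=O(x^{-5/2})$. So the right-hand side of \eqref{dE} tends to $\Phi$. \QED

Note for later use that $U'=\mu h-g$ is bounded at infinity.

\subsection{A Riccati equation}

Consider the operator
$$\L=-\frac32\frac{\d^2}{\d x^2}+2U$$
on $(0,\infty)$. Its potential is at least $3/x^2$ and tends to $\infty$ at both ends. So $\L$ is in the limit point case at both ends, and it defines a positive self-adjoint operator with compact resolvent and simple eigenvalues. We denote these by $-\zeta_1<-\zeta_2<\cdots$.

The equation $(\L+z)\chi=0$ reads
\begin{equation}\label{schr}
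\chi''=Q\chi\,,\qquad Q=\tfrac43U+\tfrac23z\,.
\end{equation}
It has a regular singular point at $0$, with exponents $-1$ and $2$. By \eqref{laurent}, a series $\sum_{n\geq-1}a_nx^n$ solves it if and only if
$$(n+1)(n-2)a_n=\frac{2z}3a_{n-2}+\frac{4\lambda}{15}a_{n-4}+\frac{4\mu}9a_{n-5}-\frac{8E}{63}a_{n-6}+\cdots\,.$$
This forces $a_0=0$, and the condition for $n=2$ is then void. Hence every solution is such a series, $a_{-1}$ and $a_2$ are arbitrary, and
\begin{equation}\label{coef}
a_1=-\frac z3a_{-1}\,,\quad a_3=\Big(\frac\lambda{15}-\frac{z^2}{18}\Big)a_{-1}\,,\quad9a_5=-\Big(\frac{z^3}{54}+\frac{\lambda z}{45}+\frac{4E}{63}\Big)a_{-1}\,.
\end{equation}
Let $\theta_z$ and $\varphi_z$ be the solutions with $(a_{-1},a_2)=(1,0)$ and $(0,1)$. Both are entire in $z$. Only multiples of $\varphi_z$ are square integrable at $0$, so the eigenfunctions of $\L$ are the $\varphi_{\zeta_j}$. Set
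$$\hbar=\tfrac32\mu\,,\qquad p(z)=\tfrac23z^3-\lambda z+E\,.$$

\begin{proposition}\label{P1}
The equation $\hbar^2\Psi''=p\Psi$ has a solution whose zeros in the complex plane are exactly the $\zeta_j$. Moreover $\|\varphi_{\zeta_j}\|_2^2=27/(2\mu)$ for every $j$.
\end{proposition}

\proof We start by constructing the solution of \eqref{schr} which decays at infinity. Let $\eta$ be a smooth function equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Applying the differential expression $\L+z$ to $\eta\theta_z$ gives a function $f_z$ with compact support in $(0,\infty)$. For $z\notin\{\zeta_j\}$, put
$$\chi_z=\eta\theta_z-(\L+z)^{-1}f_z\,.$$
This solves \eqref{schr}, and is meromorphic in $z$ as an element of $L^2(1,\infty)$. Near $0$ the second term is a square integrable solution, so
$$\chi_z=\theta_z+m(z)\varphi_z$$
for a meromorphic function $m$. An integration by parts gives
$$\int_0^\infty f_z\varphi_z\,\d x=\tfrac32(\varphi_z\theta_z'-\varphi_z'\theta_z)=-\tfrac92\,.$$
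By the spectral theorem, the poles of $m$ are therefore exactly the $\zeta_j$, with residues $9/(2\|\varphi_{\zeta_j}\|_2^2)$.

Now introduce ${\mathcal P}\chi=(U-z)\chi'-\frac12U'\chi$. If $\chi$ solves \eqref{schr}, then
$$(\partial_x^2-Q){\mathcal P}\chi=\big(-\tfrac12U'''+2QU'+Q'(U-z)\big)\chi=\mu\chi\,,$$
because $U'''=8UU'-2\mu$. If $\chi$ is also holomorphic in $z$, then $(\partial_x^2-Q)\partial_z\chi=\frac23\chi$. Hence ${\mathcal D}=\hbar\partial_z-{\mathcal P}$ maps solutions to solutions.

By \eqref{laurent} and \eqref{coef}, the coefficients of $x^{-1}$ and $x^2$ in ${\mathcal P}\chi$ are respectively
$$\tfrac92a_2\qquad\hbox{and}\qquad9a_5-3za_3+\tfrac27Ea_{-1}=\tfrac29p(z)a_{-1}\,.$$
These two coefficients vanish for $\partial_z\theta_z$ and $\partial_z\varphi_z$, and they determine a solution. So ${\mathcal D}\theta_z=-\frac29p\varphi_z$ and ${\mathcal D}\varphi_z=-\frac92\theta_z$, whence
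$${\mathcal D}\chi_z=-\tfrac92m\,\theta_z+\big(\hbar m'-\tfrac29p\big)\varphi_z\,.$$

Take $z>0$. As $Q\geq2z/3$, the solution $\chi_z$ decays exponentially at infinity, and so does $\chi_z'$ by \eqref{interp}. Thus ${\mathcal P}\chi_z\in L^2(1,\infty)$, and we have seen that the same holds for $\partial_z\chi_z$. By the limit point property, ${\mathcal D}\chi_z$ is a multiple of $\chi_z$, necessarily $-\frac92m\chi_z$. In terms of $W=\frac92m$, this says
\begin{equation}\label{riccati}
\hbar W'+W^2=p\,,
\end{equation}
and \eqref{riccati} extends to all $z$ by analytic continuation.

Let $\Psi$ solve $\hbar^2\Psi''=p\Psi$ with $\Psi(1)=1$ and $\hbar\Psi'(1)=W(1)$. Then $W=\hbar\Psi'/\Psi$, so the zeros of $\Psi$ are the poles of $m$. These zeros are simple, and comparing residues gives $\hbar=81/(4\|\varphi_{\zeta_j}\|_2^2)$. \QED

\subsection{Proof of Theorem \ref{T1} and Corollary \ref{C1}}

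We use two known facts on cubic oscillators.

\medskip
\noindent(a) (See \cite[Section 7.4]{hille} and \cite{sibuya}.) Let $p$ be a cubic polynomial with positive leading coefficient, and let $S_k=\{|\arg z-2\pi k/5|<\pi/5\}$ for $k$ modulo $5$. In each $S_k$, a non-zero solution of $\hbar^2\Psi''=p\Psi$ either decays or grows exponentially, uniformly in closed subsectors. It cannot decay in two adjacent sectors. If it grows in two adjacent sectors, then it has infinitely many zeros whose arguments tend to that of their common boundary ray.

\medskip
\noindent(b) (See \cite{CGM,GM}.) For $\beta>0$, the spectrum of $-\d^2/\d s^2+s^2+\i\sqrt\beta s^3$ consists of real simple eigenvalues $\varepsilon_0(\beta)<\varepsilon_1(\beta)<\cdots$, which are analytic in $\beta$. As $\beta\to0$, $\varepsilon_n(\beta)\to2n+1$, and $\varepsilon_0(\beta)$ has the asymptotic expansion $\sum_je_j\beta^j$.

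\medskip
The function $\Psi$ of Proposition \ref{P1} has only negative zeros. By (a), it decays in exactly one sector of each adjacent pair, except possibly for the pair $(S_2,S_{-2})$. If it decayed in $S_0$, it would grow in $S_{\pm1}$ and decay in both $S_2$ and $S_{-2}$, which are adjacent. So $\Psi$ decays in $S_1$ and $S_{-1}$. These sectors contain the two ends of every vertical line. Hence $t\mapsto\Psi(\i t)$ is an eigenfunction of $H_{\lambda,\mu}$ with eigenvalue $E$.

It remains to see that $E$ is the lowest eigenvalue. By (a), the eigenvalue problem is the same on all vertical lines. On the line $z=\xi+\i t$ with $\xi=\sqrt{\lambda/2}$, we have
$$\lambda z-\tfrac23z^3=\tfrac43\xi^3+2\xi t^2+\tfrac23\i t^3\,.$$
Setting $t=(\hbar^2/2\xi)^{1/4}s$, we find that the eigenvalues of $H_{\lambda,\mu}$ are
\begin{equation}\label{En}
\En_n=\tfrac16(2\lambda)^{3/2}+\tfrac32\mu(2\lambda)^{1/4}\,\varepsilon_n\big(\tfrac23\mu(2\lambda)^{-5/4}\big)\,,\qquad n\geq0\,.
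\end{equation}
Fix $\mu$. For some $n$, the equality $E=\En_n$ holds for uncountably many $\lambda$, and so for all $\lambda>0$ by analyticity.

Taylor's formula for $1-\e^{-\mu\A}$ gives the asymptotic expansion, as $\lambda\to\infty$,
\begin{equation}\label{exp}
\Phi(\lambda,\mu)\sim\sqrt{\lambda/2}-\sum_{k\geq1}\frac{(-\mu)^k}{k!}\,\frac{M_k\,\Gamma((5k-2)/4)}{2\sqrt{2\pi}}\,\lambda^{(2-5k)/4}\,.
\end{equation}
The term $k=1$ is $\mu\N_0(\A\e^{-\lambda\sigma})$, which equals $\mu\N_0(R\sigma\e^{-\lambda\sigma})$ since $Z$ and $-Z$ have the same law. Integrating the difference of the two formulas \eqref{range} over $x$ gives
$$\N_0\big(R(1-\e^{-\lambda\sigma})\big)=\tfrac32(2\lambda)^{1/4}\,.$$
So this term is the derivative of $\frac32\mu(2\lambda)^{1/4}$. By Lemma \ref{L2},
$$E=\tfrac16(2\lambda)^{3/2}+\tfrac32\mu(2\lambda)^{1/4}+O(1)\,,$$
and comparison with \eqref{En} forces $2n+1=1$. Thus $E=\En$, and Theorem \ref{T1} follows from Lemma \ref{L2}.

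Finally, integrate \eqref{exp} term by term, and compare the coefficient of $\mu^k\lambda^{(6-5k)/4}$ with that in \eqref{En} for $n=0$. We get
$$\frac{(-1)^kM_k\,\Gamma((5k-6)/4)}{2\sqrt{2\pi}\,k!}=\frac94\Big(\frac23\Big)^k2^{(6-5k)/4}e_{k-1}\,,$$
which is Corollary \ref{C1}. \QED

\subsection{Proof of Theorem \ref{T2}}

We have just shown that $\Psi$ is a multiple of $\psi$, so $z_j=\zeta_j$.

We use the following construction of the disk, due to Le Gall \cite{LGdisk}. Let $Y$ be $\sqrt3$ times a five-dimensional Bessel bridge from $0$ to $0$ with duration $\ell$. Given $Y$, take a Poisson family of snake excursions with intensity $2\,\d t\,\N_{Y_t}(\,\cdot\,;\min Z>0)$ on $[0,\ell]$. Then the sum of the occupation measures of their heads is distributed as the image of the volume measure of the disk under $d(\rho,\cdot)$. The exponential formula gives
\begin{equation}\label{disk}
\E_\ell\big(\e^{-\lambda V_{\rm D}-\mu A_{\rm D}}\big)=\E\Big(\exp\Big(-2\int_0^\ell w(Y_t)\,\d t\Big)\Big)\,.
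\end{equation}

Let $k_t$ and $k_t^0$ be the heat kernels of $\L$ and of $\L_0=\L-2w=-\frac32\d^2/\d x^2+3/x^2$. The Doob transform of $-\L_0$ by $x^2$ generates $\sqrt3$ times a five-dimensional Bessel process. By the Feynman--Kac formula, if $Y$ is replaced by the bridge from $x$ to $x$, the right-hand side of \eqref{disk} becomes $k_\ell(x,x)/k^0_\ell(x,x)$. These bridges converge in law to $Y$ as $x\to0$, and $w$ is continuous and nonnegative on $[0,\infty)$. So \eqref{disk} is the limit of this ratio.

On the one hand,
$$k^0_\ell(x,x)=\frac x{3\ell}\,\e^{-x^2/3\ell}\,I_{3/2}\Big(\frac{x^2}{3\ell}\Big)\sim\frac{2x^4}{27\sqrt{6\pi}\,\ell^{5/2}}\,.$$
On the other hand, by Proposition \ref{P1},
$$x^{-4}k_\ell(x,x)=\frac{2\mu}{27}\sum_{j\geq1}\e^{\ell z_j}\big(x^{-2}\varphi_{z_j}(x)\big)^2\,.$$
Each factor $x^{-2}\varphi_{z_j}(x)$ tends to $1$. The terms with $j\geq J$ contribute at most $\e^{\ell z_J/2}x^{-4}k^0_{\ell/2}(x,x)$, which tends to $0$ as $J\to\infty$, uniformly in $x\leq1$. We may therefore pass to the limit term by term, and the theorem follows. \QED

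\subsection{Proof of Corollary \ref{C2}}

Take $\mu=1$ and write $L(q)=\E(\e^{-qA})$. Define $-\lambda_*\in[-\infty,0]$ as the abscissa of convergence of
$$G(\lambda)=\N_0(\sigma\e^{-\lambda\sigma-\A})=\int_0^\infty\e^{-\lambda v}L(v^{5/4})\frac{\d v}{2\sqrt{2\pi v}}\,.$$
By Theorem \ref{T1}, $G=\partial_\lambda^2\En$ on $(0,\infty)$. By Landau's theorem, the Laplace transform of a positive measure is singular at its abscissa of convergence when the latter is finite. It therefore suffices to prove that
\begin{equation}\label{goal}
0<\lambda_*<\infty\qquad\hbox{and}\qquad\lim_{v\to\infty}v^{-1}\log L(v^{5/4})=-\lambda_*\,.
\end{equation}
Indeed, de Bruijn's Tauberian theorem \cite[Theorem 4.12.9]{BGT} then gives
$$\log\P(A\leq x)\sim\inf_{q>0}(qx-\lambda_*q^{4/5})=-4^45^{-5}\lambda_*^5x^{-4}\,.$$

For real $\lambda$, define $h(x,\lambda)\in(0,\infty]$ by the last expression in \eqref{h}. We claim that
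\begin{equation}\label{absc}
-\lambda_*=\inf\{\lambda:h(x,\lambda)<\infty\hbox{ for all }x>0\}\,.
\end{equation}
Clearly $h(x,\lambda)\leq G(\lambda)$. Conversely, let $\delta>0$ and $K=|\lambda|+1$. The event $\{\A>K\sigma\}$ contributes at most $\N_0(\sigma\e^{-\sigma})$ to $G(\lambda)$. By invariance under uniform re-rooting \cite{LGW}, the conditional mean of $R$ given $(\sigma,\A)$ is $\A/\sigma$. So on $\{\A\leq K\sigma\}$, the conditional probability that $R<2K$ is at least $1/2$. Cutting $[0,2K)$ into intervals of length $\delta$, we get
$$G(\lambda)\leq\N_0(\sigma\e^{-\sigma})+2\sum_{1\leq j\leq2K/\delta+1}h(j\delta,\lambda-\delta)\,,$$
and \eqref{absc} follows.

Next fix $a>0$, take $\lambda=a$ in the definition of $U$, and set for $n\geq1$
$$h_n(x)=\frac{(-1)^{n-1}}{n!}\partial_\lambda^nU(x)=\frac1{n!}\N_0\big(\sigma^n\e^{-a\sigma-\A-(x-R)\sigma};R<x\big)\,.$$
These functions are positive and bounded, and they vanish at $0$. By \eqref{PI},
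\begin{equation}\label{hn}
-\tfrac12h_n''+4Uh_n={\bf 1}_{\{n=1\}}+2\sum_{i=1}^{n-1}h_ih_{n-i}\,.
\end{equation}
Since $U$ increases with $\lambda$, Lemma \ref{L1} for $\lambda=0$ shows that $4U\geq c>0$, with $c$ independent of $a$. By the maximum principle, $c\sup h_n$ is at most the supremum of the right-hand side of \eqref{hn}. Comparison with the Catalan recursion gives $\sup h_n\leq C^n$, with $C$ independent of $a$.

Let $\gamma$ be the Dirichlet Green function of $-\frac12\d^2/\d x^2+4U$ on an interval with compact closure in $(0,\infty)$. For $x,y$ in this interval, the maximum principle also gives
$$h_n(x)\geq\frac{\gamma(x,y)}{\gamma(y,y)}h_n(y)\,,\qquad h_{m+n}(x)\geq2\int\gamma(x,y)h_m(y)h_n(y)\,\d y\,.$$
By the second inequality, a constant multiple of $\min_{[1,2]}h_n$ is supermultiplicative. Fekete's lemma and the first inequality show that $h_n(x)^{1/n}\to1/\kappa$ for all $x$, where $1/C\leq\kappa<\infty$. As $h(x,a-t)=\sum_nnh_n(x)t^{n-1}$ for $t\geq0$, \eqref{absc} gives $\kappa=a+\lambda_*$. Choosing $a<1/C$, we obtain $0<\lambda_*<\infty$.

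Finally, put $f(v)=\e^{\lambda_*v}L(v^{5/4})$. Since $L$ decreases, the definition of $\lambda_*$ gives $f(v)=O(\e^{\epsilon v})$ for every $\epsilon>0$. This is the upper bound in \eqref{goal}. Let $\Gamma_n$ be a gamma variable with shape $n-1/2$ and rate $\kappa$. Then
$$h_n(1)\leq\frac1{n!}\N_0(\sigma^n\e^{-a\sigma-\A})=\frac{\Gamma(n-1/2)}{2\sqrt{2\pi}\,n!}\,\kappa^{1/2-n}\,\E(f(\Gamma_n))\,,$$
so $\E(f(\Gamma_n))\geq\e^{-o(n)}$. For $\delta\in(0,1)$, the event $\{|\kappa\Gamma_n/n-1|>\delta\}$ has exponentially small probability. By the Cauchy--Schwarz inequality, its contribution to $\E(f(\Gamma_n))$ is exponentially small too. Hence $f(v)\geq\e^{-o(n)}$ for some $v$ with $|\kappa v/n-1|\leq\delta$, and by monotonicity
$$\log L\big(((1-\delta)n/\kappa)^{5/4}\big)\geq-\lambda_*(1+\delta)n/\kappa-o(n)\,.$$
Since $\delta$ is arbitrary, \eqref{goal} is proved. \QED

\subsection{Proof of Theorem \ref{T3} and Corollary \ref{C3}}

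We use the slice decomposition of Bouttier and Guitter \cite{BGcf}, which is equivalent to the bijection of \cite{BDG2}. Label each vertex by its distance to $\rho$. The labels around the root face form a Motzkin path from $0$ to $0$. Cutting along leftmost geodesics to $\rho$ gives one slice for each step $m\to m-1$ or $m\to m$. Let $r_m$ and $s_m$ be the generating functions of these two kinds of slices. Let $T$ be the tridiagonal matrix indexed by the nonnegative integers with
$$T_{m,m+1}=1\,,\qquad T_{m,m}=s_m\,,\qquad T_{m,m-1}=r_m\,.$$
A slice is either a single edge $m\to m-1$, or has a face at its base, whose other edges carry slices in turn. This gives
\begin{equation}\label{slices}
\begin{gathered}
W_n=u_0(T^n)_{0,0}\,,\\
r_m=u_m+\sum_kp_k(T^{k-1})_{m,m-1}\,,\qquad s_m=\sum_kp_k(T^{k-1})_{m,m}\,,
\end{gathered}
\end{equation}
where $u_m$ is the weight of a vertex with label $m$. These identities are stated in \cite{BGcf} for constant vertex weights. They hold for arbitrary $u_m$ because the decompositions preserve labels: as usual a slice is charged for the vertices off its right boundary, and for the single edge this is the endpoint with label $m$. Here we take $u_m=u+bm$.

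Set $B=T-\sum_kp_kT^{k-1}$. The coefficient of each monomial in $B$ is a banded matrix, so all products below are well defined. By \eqref{slices},
$$B_{m,m}=0\quad(m\geq0)\,,\qquad B_{m,m-1}=u+bm\quad(m\geq1)\,.$$
Write $B=B_++B_-$, with $B_+$ strictly upper and $B_-$ strictly lower triangular. Since $B$ commutes with $T$, we have $[T,B_-]=-[T,B_+]$. The first commutator is lower triangular and the second is upper triangular, so both are diagonal. The diagonal entries of $[T,B_-]$ are $B_{1,0}=u+b$ at $0$, and $B_{m+1,m}-B_{m,m-1}=b$ at $m\geq1$. Thus
$$[T,B_-]=b\,{\rm Id}+u\,\Pi\,,$$
where $\Pi$ is the projection on the coordinate $0$. It follows that
$$[T^n,B_-]=b\,n\,T^{n-1}+u\sum_{i+j=n-1}T^i\,\Pi\,T^j\,.$$
Row $0$ of $B_-$ and column $0$ of $B_+$ vanish, so the $(0,0)$ entry of the left-hand side is $(T^nB)_{0,0}$. Taking this entry and multiplying by $u$ gives \eqref{tutte}. \QED

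\noindent{\bf Proof of Corollary \ref{C3}:}\hskip10pt
(i) Count rooted unhandled maps whose root face has degree $n+1$, with weight $u$ per vertex, $p_k$ per other face of degree $k$, and $b$ to the power of the Euler genus. Delete the root edge. Bridges give the first sum in \eqref{tutte}, and edges separating two faces give the second. A twisted root edge can be added to a root face of degree $n-1$ in $n$ ways, which gives the last term. Together with $W_0=u$, the equations \eqref{tutte} have a unique solution, by induction on the number of edges. So this generating function is $W_{n+1}$, and we compare the coefficients of $b^k$.

(ii) By (i), $q_{n,k}/q_{n,0}$ is the mean of $\Delta_k$ for a uniform rooted planar quadrangulation with $n$ faces. Let $\Sigma_n$ and $D_n$ be the sum and the maximum of the distances of its $n+2$ vertices to $\rho$. Then $\Sigma_n\leq(n+2)D_n$ and
$$0\leq\Sigma_n^k-k!\,\Delta_k\leq k^2(n+2)^{k-1}D_n^k\,.$$
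By \cite{CS}, $(9/8)^{1/4}n^{-5/4}\Sigma_n$ converges in law to $A$, and every moment of $n^{-1/4}D_n$ is bounded. The claim follows by uniform integrability. \QED

\end{document}
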